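\documentclass[onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\rmd}{{\mathrm d}}
\newcommand{\rme}{{\mathrm e}}
\newcommand{\pf}[1]{\medskip\noindent{\it #1.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}
\begin{document}

\title{\sffamily Functional renormalization with a position-dependent mass:\\
exact ground-state energy of random manifolds at large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The large-$N$ functional renormalization group (FRG) for a manifold in a
random potential recovers the M\'ezard--Parisi solution when replica symmetry
is broken continuously. It fails for non-marginal one-step breaking, as in the
short-range directed polymer. We remove this restriction at $T=0$ by letting
the running mass depend on position. We prove that every trajectory of the
extended flow is realized by an algorithm, which attains its energy and force
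correlator with a number of gradient evaluations independent of $N$. The
uniform flow gives the exact threshold of translation-invariant gradient
methods. In the continuum limit, for $d=1,2,3$ and any smooth isotropic
Gaussian disorder, the best trajectory gives the exact ground-state energy. In
the one-step phase it is a travelling front, which we construct explicitly.
\end{abstract}
\maketitle

An elastic manifold of internal dimension $d$, pinned by a random potential in
$N$ transverse directions, is one of the few glassy systems where a
renormalization group and a mean field theory can be compared in detail. These
are the FRG \cite{frg} and the replica theory of M\'ezard and Parisi (MP)
\cite{mp}. Le Doussal and Wiese (LW) \cite{lw} joined them at $N=\infty$. They
derived a closed FRG equation in any $d$, continued it with a cusp below the
Larkin mass, and recovered the MP solution by integrating over the mass, with
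no replica symmetry breaking (RSB). Le Doussal, M\"uller and Wiese \cite{lmw}
then showed with replicas that this continuation is correct for continuous RSB
and incorrect for non-marginal one-step RSB. The latter case includes the
short-range directed polymer, i.e.\ the KPZ problem. There the flow needs an
anomaly taken from the RSB solution, and cusped solutions were associated with
states out of equilibrium. Ben Arous and Kivimae have since proved the MP free
energy, on the lattice and for the continuum polymer \cite{bak}. Their methods
do not involve the FRG and do not construct low-energy configurations.

Here we show that the failure comes from lowering the mass everywhere at once.
If the mass may depend on position, the flow still needs no anomaly, but its
endpoint depends on the trajectory. Each trajectory yields an algorithm, and
hence an upper bound on the ground-state energy (Theorem \ref{t1}). The LW
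trajectory is optimal among translation-invariant gradient methods, which gives
it an exact meaning for all $d$ and all disorder (Theorem \ref{t2}). The best
trajectory gives the true ground-state energy in $d=1,2,3$ (Theorem \ref{t3}).
Near-ground states of the continuum polymer can therefore be found efficiently
at large $N$, even in its one-step phase.

Several ideas come from mean field spin glasses. Descent by small orthogonal
steps is due to Subag, and its message-passing form to Montanari, El Alaoui and
Sellke \cite{iamp}. Huang and Sellke \cite{hs} introduced unequal schedules for
several species, and found that optimal schedules can break symmetries. Fronts
are known to overcome thresholds in specially designed, spatially coupled
ensembles \cite{sc}, and kinks occur as instantons of replica theories
\cite{inst}. In the present problem nothing is designed: the ordinary
elasticity carries the front.

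We work on a periodic cubic lattice of spacing $a$ and side $L$, with
$\int_x=a^d\sum_x$. For vectors of $\mathbb R^N$ we write
$\langle u,u'\rangle=u\cdot u'/N$ and $\|u\|^2=\langle u,u\rangle$. The energy is
\begin{equation}
H[u]=\frac12\int_x (u_x-v)\cdot[(K+m^2)(u-v)]_x+\int_x V_x(u_x),
\end{equation}
where $-K$ is the lattice Laplacian and $m>0$. The centre $v$ of the well is
zero unless stated otherwise. The $V_x$ are independent centred Gaussian fields
with $V_x(0)=0$ and
\begin{equation}
\overline{[V_x(u)-V_x(u')]^2}=2Na^{-d}\,[B(0)-B(\|u-u'\|^2)],\qquad
Y(z)\equiv-2B'(z)=\int_0^\infty \rme^{-\kappa z}\rho(\rmd\kappa).
\end{equation}
This is the usual model up to a constant of mean zero, and it includes
long-range disorder. The Laplace representation ensures that the field exists
for all $N$. We assume only that $\rho$ is a nonzero finite positive measure on
$(0,\infty)$ with finite moments. Put
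\[
y(r)=Y(2r),\qquad s(r)=-y'(r)=4B''(2r).
\]
Both functions are convex and decrease strictly to zero, and $s$ is log-convex.
The mean ground-state energy is $e_N=\overline{\inf H}/(NL^d)$.

For a local squared mass $\lambda_x$ with $K+\lambda$ positive definite, let
$G_{xx'}=a^{-d}[(K+\lambda)^{-1}]_{xx'}$. By $G_{xx'}^2$ we mean the square of
this entry. For uniform $\lambda$ set $I_1(\lambda)=G_{xx}$ and
$I_2(\lambda)=\int_{x'}G_{xx'}^2=-I_1'(\lambda)$. The renormalized force
correlator $\tilde Y=-2\tilde B'$ of \cite{lw} solves
\begin{equation}\label{sc}
\tilde Y(z)=Y\big(z+2r+2I_2(m^2)\,[y(r)-\tilde Y(z)]\big).
\end{equation}
At $T=0$ one has $r=0$ above the Larkin mass. The LW continuation is $r=r_m$,
the smallest $r\ge0$ with $s(r)I_2(m^2)\le1$. The cusp appears when equality
holds.

Now let $\lambda$ and $r$ depend on $x$ and on a renormalization time $t$.
Equation (\ref{sc}) extends to
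$\tilde Y_x=Y(z_x+2r_x+2\int_{x'}G_{xx'}^2[y(r_{x'})-\tilde Y_{x'}])$.
Differentiating at fixed $z_x$ gives
\begin{equation}\label{flow}
\partial_t\tilde Y_x=2\int_{x'}\frac{\delta\tilde Y_x}{\delta z_{x'}}
\Big\{\int_{x''}\partial_t(G^2_{x'x''})\,[y(r_{x''})-\tilde Y_{x''}]+A_{x'}\Big\},
\qquad A_x=\dot r_x-\int_{x'}G_{xx'}^2\,s(r_{x'})\dot r_{x'} .
\end{equation}
For uniform fields the first term is the LW $\beta$-function, and $A$ is an
anomaly. We require $A_x=0$. In a uniform flow this forces either $\dot r=0$ or
$sI_2=1$. Nonuniform flows have much more freedom. To describe it, define for
positive $p_x,w_x$
\begin{equation}\label{Phi}
\Phi(p,w)=\min_{\lambda:\,K+\lambda>0}\ \int_x\big[(\lambda_x-m^2)\,p_x+G_{xx}\,w_x\big].
\end{equation}
The function being minimized is strictly convex. It diverges at the boundary of
its domain, and also at infinity because $\lambda_x>-K_{xx}$. So it has a unique
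minimizer, characterized by
\begin{equation}\label{stat}
p_x=\int_{x'}G_{xx'}^2\,w_{x'} .
\end{equation}
The minimum $\Phi$ is concave, hence continuous, and homogeneous of degree one.
For $p=\dot r$ and $w=s(r)\dot r$, (\ref{stat}) is the condition $A=0$. Thus
every increasing path $r_x(t)$ determines a running mass.

We call a {\it trajectory} a continuous, piecewise $C^1$ path $r_x(t)$ on a
compact interval, with all one-sided derivatives $\dot r_x>0$, that goes from
$r_x\equiv0$ to a uniform value $r_0\ge r_m$. The mass starts at infinity and
ends at $m^2$, and is changed at frozen $r$ wherever a jump is needed. The mean
square displacement along the flow is $r_x+\int_{x'}G_{xx'}^2y(r_{x'})$. Taking
half of it as the derivative of the energy with respect to $\lambda_x$, and
integrating by parts, leads to the definition
\begin{equation}\label{er}
e[r]=-\frac12\,y(r_0)I_1(m^2)-\frac1{2L^d}\int\rmd t\;\Phi\big(\dot r,\,s(r)\dot r\big).
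\end{equation}
For a uniform path the minimizer in (\ref{Phi}) is uniform, by uniqueness. The
LW trajectory, with $r_0\downarrow r_m$, therefore has energy
\begin{equation}\label{eu}
e_{\rm u}=-\frac12\int_0^\infty\rmd r\,\min_{\lambda\ge m^2}\big[\lambda-m^2+s(r)I_1(\lambda)\big].
\end{equation}
We denote the minimizer by $\lambda_{\rm u}(r)$; it is nonincreasing. The flow
(\ref{flow}) only motivates (\ref{er}), and no proof below relies on it.

A {\it gradient method} produces finitely many configurations $u^1,u^2,\dots$
and outputs the last. Each $u^k_x$ is a linear combination of $v$, of earlier
gradients $\nabla V_{x'}(u^j_{x'})$, and of independent standard Gaussian
vectors, which we call seeds. It contains at least one seed not used in earlier
steps, with an arbitrarily small nonzero coefficient. The coefficients and the
number of steps do not depend on $N$. The method is {\it translation invariant}
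if the seeds carry site labels and the coefficients depend only on $x-x'$.
Discrete Langevin dynamics, with any schedule of temperature and uniform mass,
is an example.

\begin{theorem}\label{t1}
Fix $d,a,L,m$, a trajectory, $z\ge0$ and $\epsilon>0$. There is a gradient
method for which the following hold with probability tending to one as
$N\to\infty$.

(i) Its output satisfies $|H[u]/(NL^d)-e[r]|\le\epsilon$.

(ii) Run it twice in the same potential with independent seeds, with wells at
$0$ and at $v$, where $\|v\|^2=z$. The centres of mass $\bar u,\bar u'$ of the
outputs satisfy $|m^4L^d\langle\bar u,\bar u'-v\rangle-\tilde Y(z)|\le\epsilon$.
Here $\tilde Y(z)\le y(r_0)$ is the solution of (\ref{sc}) with $r=r_0$.

In particular $\limsup_Ne_N\le e[r]$. For a uniform trajectory the method is
translation invariant.
\end{theorem}

\begin{theorem}\label{t2}
For any $d,a,L,m$ and any translation-invariant gradient method, $H[u]/(NL^d)$
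converges in probability to a limit that is at least $e_{\rm u}$.
\end{theorem}

To state the main result, call $\gamma(r)\ge0$ {\it admissible} if it is
nonincreasing, integrable and of bounded support. Define
\begin{equation}\label{MP}
\lambda_\gamma(r)=m^2+\int_r^\infty\gamma(r')s(r')\,\rmd r',\qquad
{\cal E}[\gamma]=\frac12\int_0^\infty\big[s\,J(\lambda_\gamma)-\lambda_\gamma+m^2\big]\rmd r,
\end{equation}
where
$J(\lambda)=\int\frac{\rmd^dq}{(2\pi)^d}[(q^2+m^2)^{-1}-(q^2+\lambda)^{-1}]$.
This is the MP functional at $T=0$. It is measured from the dimensional
reduction energy $e_{\rm DR}=-\frac12y(0)I_1(m^2)$, which diverges as $a\to0$
in $d=2,3$. We write Lim for $N\to\infty$, then $L\to\infty$, then $a\to0$; an
identity for Lim holds with both upper and lower limits.

\begin{theorem}\label{t3}
For $d=1,2,3$, every $m>0$ and every $B$ as above,
\begin{equation}\label{main}
{\rm Lim}\,(e_N-e_{\rm DR})={\rm Lim}\,\big(\inf_r e[r]-e_{\rm DR}\big)
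=\max_\gamma{\cal E}[\gamma].
\end{equation}
For $d=2,3$ the uniform trajectory attains this value. For $d=1$ it does so if
and only if $B''(z)^{-1/3}$ is concave on $[0,2r_m]$. Otherwise the value is
approached by trajectories containing travelling fronts.
\end{theorem}

We begin with the large-$N$ behaviour of gradient methods. Until the proof of
Theorem \ref{t3} we divide $H$ by $a^d$ and absorb $a^{-d}$ into $B$. Then
$\int_x$ is a sum over the $n$ sites and $G=(K+\lambda)^{-1}$. A triangular
change of variables puts any gradient method in the form
\begin{equation}\label{form}
u^k_x=\sum_{j<k}\sum_{x'}R^{kj}_{xx'}\eta^j_{x'}+(\text{seeds and }v),\qquad
\eta^k_x=\nabla V_x(u^k_x)+4\sum_{j<k}B''(z^{kj}_x)R^{kj}_{xx}\,(u^k_x-u^j_x).
\end{equation}
Conversely, any choice of the numbers $R$ defines a gradient method. The
constants $z_x^{kj}$ are the limits of $\|u^k_x-u^j_x\|^2$, which the next lemma
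determines recursively. It is a discrete form of the mean field dynamics of
\cite{ckl}, and we prove it by Gaussian conditioning \cite{cond}.

\begin{lemma}\label{l1}
As $N\to\infty$, all scalar products among the vectors in (\ref{form}) converge
in probability. In the limit the $\eta$ are orthogonal to the seeds and to $v$,
and
\begin{equation}\label{se}
\langle\eta^k_x,\eta^j_{x'}\rangle=\delta_{xx'}Y(z^{kj}_x),\qquad
V_x(u^k_x)/N=\langle u^k_x,\eta^k_x\rangle .
\end{equation}
\end{lemma}

\pf{Proof} Assume the claim before step $k$. Condition on the seeds and on the
earlier gradients. Each earlier point is a function of previous observations,
so the conditional law is the same as if these points were deterministic. In
particular the $V_x$ remain independent. Fix $x$ and omit it. With
$z=\|u-u'\|^2$,
\[
\overline{\nabla V(u)\nabla V(u')^{\sf T}}=Y(z)\,{\bf 1}-4B''(z)(u-u')(u-u')^{\sf T}/N .
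\]
Let $\Gamma$ be the covariance of the gradients at $u^1,\dots,u^{k-1}$. On
components orthogonal to the span of the points it acts as the matrix
$Y(\|u^l-u^j\|^2)$. On the span it is the gradient covariance of a fixed field,
in bounded dimension, at the points $u^j/\sqrt N$. These points are distinct in
the limit, thanks to the new seeds, and the field has a positive spectral
density. So the matrix $Y^{lj}=Y(z^{lj})$, $l,j<k$, is invertible, and
$\Gamma^{-1}$ is bounded with probability tending to one.

Put $\omega^j=\sum_{l<k}(Y^{-1})^{jl}\eta^l$. By the induction hypothesis,
$\langle u^l,\omega^j\rangle\to R^{lj}_{xx}$ for $l\le k$, where $R^{lj}=0$ for
$j\ge l$. Hence, up to errors of vanishing norm,
\[
(\Gamma\omega)^l=\eta^l-4\sum_{j<l}B''(z^{lj})R_{xx}^{lj}(u^l-u^j)=\nabla V(u^l).
\]
So $\omega$ is, to the same accuracy, $\Gamma^{-1}$ applied to the observed
gradients. The conditional mean of $\nabla V(u^k)$ is therefore
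$\sum_{j<k}[Y^{kj}\omega^j-4B''(z^{kj})R_{xx}^{kj}(u^k-u^j)]$, and that of
$\eta^k$ is $\sum_{j<k}Y^{kj}\omega^j$. The remainder is Gaussian with
covariance at most $Y(0){\bf 1}$. Outside a subspace of bounded dimension its
components are independent, with limiting variance
$Y(0)-\sum_{j,l<k}Y^{kj}(Y^{-1})^{jl}Y^{lk}$. The law of large numbers gives the
first identity in (\ref{se}) and the stated orthogonality.

Finally, the conditional mean of $V(u^k)/N$ is, up to $o(1)$,
\[
\sum_{j<k}\big\langle Y^{kj}(u^k-u^j)+Y(\|u^j\|^2)u^j,\ \omega^j\big\rangle
\to\sum_{j<k}Y^{kj}R^{kj}_{xx}=\lim\langle u^k,\eta^k\rangle ,
\]
and its conditional variance is $O(1/N)$.\eop

From now on scalar products denote these limits, so we may treat all vectors as
elements of one Hilbert space.

\pf{Proof of Theorem \ref{t1}} The algorithm runs the flow backwards. At stage
$k$ it has centres $c^k_x$ and squared radii $r^k_x>0$. It evaluates the
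gradient at $M$ points $v+c^k_x+\sqrt{r^k_x}\,\xi$, each with a new seed $\xi$,
and averages the resulting $\eta$ to obtain $f^k_x$. By Lemma \ref{l1},
\begin{equation}\label{ff}
\langle f^k_x,f^j_{x'}\rangle=\delta_{xx'}\,Y\big(\|c^k_x-c^j_x\|^2+r^k_x+r^j_x\big),
\end{equation}
up to a term $O(1/M)$ when $j=k$. For a fixed number of stages all scalar
products are continuous in $1/M$. We may thus drop this term and choose $M$
large at the end.

In the first phase, $-k_0\le k\le0$, all radii equal $r_0$. Start from
$c^{-k_0}=0$ and set $c^{k+1}=-(K+m^2)^{-1}f^k$ for $k<0$. Consider the map
\[
D\mapsto 2I_2(m^2)\,[y(r_0)-Y(z+2r_0+D)],\qquad D\ge0 .
\]
It is increasing and bounded. Its slope is less than one for $z+D>0$, because
$r_0\ge r_m$. Its iterates therefore converge to a unique fixed point, which
corresponds to the solution of (\ref{sc}). By (\ref{ff}), the numbers
$\|c^k_x-c^{k-1}_x\|^2$ are iterates of this map with $z=0$, so they tend to
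zero. As $k_0\to\infty$,
\begin{equation}\label{root}
\frac1n\sum_x\Big[\frac12\langle c^0_x,[(K+m^2)c^0]_x\rangle+\langle c^0_x,f^0_x\rangle\Big]
\to-\frac12y(r_0)I_1(m^2).
\end{equation}
For the two runs in (ii), the numbers $\|c^k_x-c'^k_x\|^2$ are iterates of the
map with the given $z$. Hence $\langle f^{-1}_x,f'^{-1}_x\rangle\to\tilde Y(z)$.

In the second phase take a fine partition of the trajectory, read backwards:
$r_0=r^0_x>r^1_x>\dots>r^{k_*}_x>0$, with $r^{k_*}$ of the order of the mesh.
Put $p^k=r^k-r^{k+1}$ and $w^k=y(r^k)-y(r^{k-1})$. Let $G^k$ be the propagator
of the minimizer $\lambda^k$ in $\Phi(p^k,w^k)$. The increments
$\Delta^k=c^{k+1}-c^k$ are
\[
\Delta^0_x=\sqrt{p^0_x}\,\xi_x,\qquad \Delta^k=-G^k(f^k-f^{k-1})\quad(1\le k<k_*),
\]
with new seeds $\xi_x$. We claim that $\|\Delta^k_x\|^2=p^k_x$ and that
$\Delta^k_x$ is orthogonal to every $c^j_{x'}$ with $j\le k$. This is clear for
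$k=0$. If it holds for $k-1$, then for all $j<k$
\[
\|c^k_x-c^j_x\|^2+r^k_x=\|c^{k-1}_x-c^j_x\|^2+r^{k-1}_x .
\]
By (\ref{ff}), the vectors $f^k_x-f^{k-1}_x$ are then orthogonal to all earlier
$f$ and to each other, with squared norms $w^k_x$. The $c^j$ with $j\le k$ are
combinations of earlier $f$ and of seeds, so $\Delta^k$ is orthogonal to them.
Its norm is given by (\ref{stat}). This proves the claim.

The output is one of the points of stage $k_*$. By (\ref{se}) and symmetry among
these points, its potential energy is
$N\sum_x\langle c^{k_*}_x,f^{k_*}_x\rangle$. By orthogonality, $H/N$ splits into
the first-phase term (\ref{root}), two seed terms of the order of the mesh, and
one term for each $1\le k<k_*$. Writing $K+m^2=(G^k)^{-1}-(\lambda^k-m^2)$, that
term is
\[
\frac12\sum_x\big[G^k_{xx}w^k_x-(\lambda^k_x-m^2)p^k_x\big]-\sum_xG^k_{xx}w^k_x
=-\frac12\Phi(p^k,w^k).
\]
As the mesh tends to zero, the sum converges to the integral in (\ref{er}). This
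proves (i).

For (ii), $\Delta^0$ is orthogonal to $v$ and to all vectors of the other run.
The same induction, with $v+c'^j$ in place of $c^j$, extends this to every
$\Delta^k$. The roles of the two runs can be exchanged, so
$\langle u_x,u'_{x'}-v\rangle=\langle c^0_x,c'^0_{x'}\rangle$. This tends to
$[(K+m^2)^{-2}]_{xx'}\tilde Y(z)$, and summing over $x,x'$ gives (ii). The bound
on $e_N$ follows from (i) and $\inf H\le H[0]=0$.\eop

\pf{Proof of Theorem \ref{t2}} Let $u=u^{k_*}$ and $\eta=\eta^{k_*}$. Let
$\Pi_k$ project on the span of all seeds and all $\eta^j_x$ with $j\le k$. Put
\[
r_k=\|u_x-\Pi_ku_x\|^2,\qquad \hat y_k=\|\Pi_k\eta_x\|^2 .
\]
Neither depends on $x$. The $r_k$ decrease to $r_{k_*-1}=0$, and $\hat y_0=0$.

We first show that $\hat y_k\le y(r_{k-1})$. Enlarge the Hilbert space and take
$M$ points $\Pi_{k-1}u_x+\zeta_i$. Here the $\zeta_i$ have squared norm
$r_{k-1}$ and are orthogonal to each other and to the range of $\Pi_{k-1}$.
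That range contains $u^1_x,\dots,u^k_x$, so the new points are at the same
distances from these as $u_x$ is. The kernel $Y(\|\cdot-\cdot\|^2)$ is positive
definite, so vectors $\eta$ obeying (\ref{se}) can be attached to the new
points. They all have the same projection as $\eta_x$ on the span of
$\eta_x^1,\dots,\eta_x^k$, namely $\Pi_k\eta_x$. So does their average, whose
squared norm tends to $y(r_{k-1})$ as $M\to\infty$. The inequality follows.

By Lemma \ref{l1}, $H/N$ tends to
$\sum_x[\frac12\langle u_x,[(K+m^2)u]_x\rangle+\langle u_x,\eta_x\rangle]$.
Split this along $\Pi_0$ and the projections $\Pi_k-\Pi_{k-1}$. The $\Pi_0$ part
is nonnegative. In the $k$-th part, complete the square with the mass
$\lambda_k=\lambda_{\rm u}(r_{k-1})$, noting that the vectors
$(\Pi_k-\Pi_{k-1})\eta_x$ at different sites are orthogonal. This gives
\[
-\lim\frac{2H}{Nn}\le\sum_{k=1}^{k_*-1}\big[(\lambda_k-m^2)(r_{k-1}-r_k)
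+I_1(\lambda_k)(\hat y_k-\hat y_{k-1})\big].
\]
Since $\lambda_{\rm u}$ is nonincreasing, the first sum is at most
$\int_0^\infty(\lambda_{\rm u}-m^2)\,\rmd r$. The numbers $I_1(\lambda_k)$ are
positive and nonincreasing in $k$. By summation by parts, the second sum can
only grow if each $\hat y_k$ is replaced by $y(r_{k-1})$, with $r_{-1}=\infty$.
It is then at most $\int_0^\infty sI_1(\lambda_{\rm u})\,\rmd r$. The total is
$-2e_{\rm u}$.\eop

The matching lower bound on the ground state is Guerra's bound \cite{guerra}. We
derive the form that we need.

\begin{lemma}\label{l2}
For every admissible $\gamma$ and all $N,L,a$,
$\ e_N\ge-\frac12\int_0^\infty[\lambda_\gamma-m^2+sI_1(\lambda_\gamma)]\,\rmd r$.
\end{lemma}

\pf{Proof} By continuity we may take $\gamma=\gamma_i$ on $[r_i,r_{i-1})$ and
$\gamma=0$ beyond $r_0$, where $r_0>\dots>r_k=0$ and
$0=\gamma_0<\gamma_1\le\dots\le\gamma_k<\gamma_{k+1}=\beta$. Put $y_i=y(r_i)$,
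$y_{-1}=0$ and $\sigma=\lambda_\gamma(0)-m^2$. For $0\le i\le k$ let $b^i_x$ be
independent Gaussian vectors whose components have variance $y_i-y_{i-1}$, and
let $b=\sum_ib^i$. Define
\[
H_\tau=\tfrac12u\cdot[K+m^2+(1-\tau)\sigma]u+\sqrt\tau\,\textstyle\sum_xV_x(u_x)+\sqrt{1-\tau}\;b\cdot u .
\]
For a finite set ${\cal U}$ of configurations put
$X_k=\beta^{-1}\ln\sum_{u\in\cal U}\rme^{-\beta H_\tau}$ and
$X_{i-1}=\gamma_i^{-1}\ln{\mathbb E}_{b^i}\rme^{\gamma_iX_i}$. Let
$\varphi(\tau)$ be the mean of $X_0$. Gaussian integration by parts gives
\[
\varphi'=\frac\sigma2[u\cdot u]_0+\frac12\sum_{i=0}^k(\gamma_{i+1}-\gamma_i)
\big[C_k(u,u)-C_i(u,u')\big]_i,\qquad
C_i(u,u')=\sum_x\overline{V_x(u_x)V_x(u'_x)}-y_i\,u\cdot u' .
\]
Here $[\,\cdot\,]_i$ averages over two configurations that share
$V,b^0,\dots,b^i$ and are otherwise independent. Each $b^l$ with $l\ge1$ is
drawn with weight $\rme^{\gamma_l(X_l-X_{l-1})}$, and the configuration is then
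drawn from the Gibbs measure.

The law of a single configuration is the same for $u$ and $u'$ and for all $i$.
With $z_x=\|u_x-u'_x\|^2$, we may therefore replace $C_k(u,u)-C_i(u,u')$ by
\[
N\sum_x\big[B(0)-B(z_x)-y_iz_x/2\big]-(y_k-y_i)\,u\cdot u .
\]
The terms in $u\cdot u$ cancel, because
$\sum_i(\gamma_{i+1}-\gamma_i)(y_k-y_i)=\sigma$. The bracket is concave in
$z_x$, with maximum $\int_0^{r_i}(y-y_i)\,\rmd r$ at $z_x=2r_i$. Summing over $i$
gives $\varphi'\le\frac{Nn}2\int_0^\infty(\lambda_\gamma-m^2)\,\rmd r$.

At $\tau=1$ we have $\varphi\ge-\overline{\min_{\cal U}H}$. At $\tau=0$ we have
$X_k\le\beta^{-1}\ln|{\cal U}|+\frac12b\cdot(K+\lambda_\gamma(0))^{-1}b$. In this
bound, the Gaussian integral over $b^i$ lowers the mass from
$\lambda_\gamma(r_i)$ to $\lambda_\gamma(r_{i-1})$ and adds
$\frac{Nn}2\int_{r_i}^{r_{i-1}}sI_1(\lambda_\gamma)\,\rmd r$. The average over
$b^0$ adds the same integral over $[r_0,\infty)$. Now let $\beta\to\infty$, and
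then let ${\cal U}$ increase to a dense set.\eop

\pf{Proof of Theorem \ref{t3}} We restore the factors of $a$. For $d<4$, the
lattice functions $I_1(m^2)-I_1(\lambda)$ and $I_2(\lambda)$ converge under Lim
to $J(\lambda)$ and $J'(\lambda)$, locally uniformly in $\lambda>0$. By Lemma
\ref{l2}, the lower limit of $e_N-e_{\rm DR}$ is at least ${\cal E}[\gamma]$ for
every admissible $\gamma$. By Theorem \ref{t1}, it suffices to find one
admissible $\gamma$ and trajectories for which the upper limit of
$e[r]-e_{\rm DR}$ is at most ${\cal E}[\gamma]$, up to an arbitrarily small
error.

For $d=2,3$, (\ref{eu}) gives
${\rm Lim}(e_{\rm u}-e_{\rm DR})=\frac12\int[sJ(\lambda_{\rm u})-\lambda_{\rm u}+m^2]\,\rmd r$,
where now $sJ'(\lambda_{\rm u})=1$ for $r<r_m$. On this interval
$\lambda_{\rm u}\propto s^{2/(4-d)}$. So $\gamma=-\lambda_{\rm u}'/s$ is
proportional to $-s'/s$ for $d=2$ and to $-s'$ for $d=3$, and it vanishes beyond
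$r_m$. It is admissible because $s$ is log-convex. Since
$\lambda_{\rm u}=\lambda_\gamma$, these two cases are proved.

Now let $d=1$, where $I_1(\lambda)\to1/(2\sqrt\lambda)$, and put $g_0=1/(2m)$.
We first solve the MP problem in Crisanti--Sommers form, by the usual
variational argument \cite{cs,bak}. Minimize
\begin{equation}\label{Q}
Q[g]=\int_0^\infty\ell(r,g(r))\,\rmd r,\qquad \ell(r,g)=\frac1{4g^2}-m^2+s(r)g,
\end{equation}
over concave nondecreasing $g$ with values in $[0,g_0]$. The integrand is
nonnegative, so Helly's theorem and Fatou's lemma give a minimizer $g$, and
$g(\infty)=g_0$.

Moreover $g(0)>0$. Indeed, for a small $g_c$, $\ell$ is strictly decreasing in
$g\le g_c$ at every $r$. On the interval where $g\le g_c$, the minimizer must
then coincide with its tangent at the right end. A linear start from zero would
make $Q$ infinite.

Write $g(r)=g_0-\int(r'-r)_+\,\nu(\rmd r')$ with $\nu\ge0$, and define $h$ by
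\begin{equation}\label{h}
h''=\frac1{2g^3}-s,\qquad h(0)=h'(0)=0 .
\end{equation}
The derivative of $Q$ under adding mass to $\nu$ at $r$ is $h(r)$. Hence
$h\ge0$, with equality on the support of $\nu$. Since $h\to\infty$, the zero set
$Z$ of $h$ has a largest point $r_0$, and $g=g_0$ beyond it. We have $h'=0$ on
$Z$. Also $h''=0$ almost everywhere on $Z$, so there $g(r)$ minimizes
$\ell(r,\cdot)$ over all positive values. Finally $h''(r_0)\ge0$, which says
$r_0\ge r_m$. On each {\it gap} $(r_-,r_+)$, i.e.\ each component of
$[0,r_0]\setminus Z$, the function $g$ is affine and $h$ is smooth and positive.

The slope $\gamma=g'$ is admissible, and
\begin{equation}\label{dual}
\lambda_\gamma=\frac1{4g^2}+\gamma h' .
\end{equation}
Indeed the two sides agree beyond $r_0$, and both have differential
$-\gamma s\,\rmd r$ because $h'\,\rmd\gamma=0$. Outside the gaps it follows that
$\lambda_\gamma=1/(4g^2)$. On a gap, $\int\gamma h'\,\rmd r=0$ and
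$\int gh''\,\rmd r=0$. So for $\gamma>0$ both $\int sg\,\rmd r$ and
$\int s/(2\sqrt{\lambda_\gamma})\,\rmd r$ over the gap equal
$[1/g(r_-)-1/g(r_+)]/(2\gamma)$; for $\gamma=0$ their integrands coincide.
Therefore ${\cal E}[\gamma]+{\rm Lim}\,e_{\rm DR}=-Q[g]/2$. It remains to find
trajectories with this energy.

We cross a gap by the front
\begin{equation}\label{front}
r_x(t)=\psi(t-x),\qquad \psi'=2\sqrt{g(\psi)h(\psi)},\qquad x=a,2a,\dots,L .
\end{equation}
The function $U=4gh$ is smooth and nonnegative on the closed gap, with $U=U'=0$
at both ends. Hence $U'^2\le2U\max|U''|$, and $\psi$ increases from $r_-$ to
$r_+$ over the whole real line. From $\psi''=U'(\psi)/2$ and its derivatives we
get $|\psi^{(j)}|\le C_j\psi'$ for every $j\ge1$. So all Taylor remainders below
are bounded relative to $p_x=\psi'(t-x)$, uniformly in $x$ and $t$.

We must bound $\Phi(p,w)$ from below, with $w_x=s(r_x)p_x$. Take any $\lambda$
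with $K+\lambda>0$ and write $\hat g_x=G_{xx}$. The inverse of the $2\times2$
block of $G$ on neighbouring sites $x,x'$ is a Schur complement of
$a(K+\lambda)$. The latter is positive definite with nonpositive off-diagonal
entries, so the off-diagonal entry of the complement is at most $-1/a$. This
means $G_{xx'}>0$ and $\hat g_x\hat g_{x'}-G_{xx'}^2\le aG_{xx'}$, that is
\[
G_{xx'}\ge S_{xx'}-a/2,\qquad S_{xx'}=\sqrt{\hat g_x\hat g_{x'}+a^2/4}.
\]
Insert this in the identity $(2+a^2\lambda_x)\hat g_x-G_{x,x+a}-G_{x,x-a}=a$. We
obtain $\Phi\ge\inf_{\hat g}F$, where
\begin{equation}\label{F}
F=a\sum_x\Big[p_x\Big(\frac{S_{x,x+a}+S_{x,x-a}-2\hat g_x}{a^2\hat g_x}-m^2\Big)+w_x\hat g_x\Big].
\end{equation}
In the variables $\phi_x=\ln\hat g_x$, each $S_{xx'}/\hat g_x$ is the square
root of a sum of exponentials, so it is convex. The front is discontinuous
across the bond that closes the ring. On that bond we replace $S$ by its lower
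bound $a/2$.

Evaluate $F$ at $\hat g_x=g(r_x)$. Along the front $\partial_x=-p\,\partial_r$,
$p=2\sqrt{gh}$ and $\gamma$ is constant. Therefore
\[
\partial_x\sqrt g=-\gamma\sqrt h,\qquad
\partial_x^2\sqrt g=\gamma h'\sqrt g,\qquad
g\,\partial_x(p/g)=-2(gh'-\gamma h).
\]
Away from the two end sites, the $x$-th term of (\ref{F}) is thus
\[
ap_x\Big[\frac1{4g^2}+\frac{\partial_x^2\sqrt g}{\sqrt g}-m^2+sg+O(a^2)\Big]
=ap_x\big[\ell(r_x,g(r_x))+\gamma h'(r_x)+O(a^2)\big].
\]
At the same sites, with $\pi_x=p_x/\hat g_x$,
\begin{align*}
\frac{\partial F}{\partial\phi_x}
&=\frac1a\sum_{x'=x\pm a}\Big[\frac{S_{xx'}}2(\pi_{x'}-\pi_x)-\frac{a^2(\pi_x+\pi_{x'})}{8S_{xx'}}\Big]+aw_x\hat g_x\\
&=a\Big[\frac12\partial_x\big(g\,\partial_x(p/g)\big)-\frac p{2g^2}+spg\Big]+O(a^3p_x)
=apg\Big[h''-\frac1{2g^3}+s\Big]+O(a^3p_x).
\end{align*}
The last bracket vanishes by (\ref{h}).

Now shift $\phi_x$ by an arbitrary $\delta_x$. By convexity, $F$ changes by at
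least
\[
\sum_x\Big[\frac{\partial F}{\partial\phi_x}\,\delta_x
+aw_xg(r_x)\,(\rme^{\delta_x}-1-\delta_x)\Big].
\]
For $c>0$ and $|\theta|<c$ one has
$\theta\delta+c(\rme^\delta-1-\delta)\ge-\theta^2/c$. So for small $a$ each
interior site contributes at least $-Ca^5p_x$. At the two end sites, the value
and the derivative are at most $C_ap_x$ in modulus, with $C_a$ independent of
$L$ and $t$. There $F$ contains both $aw_x\rme^{\phi_x}$ and
$\frac12p_x\rme^{-\phi_x}$. Keeping both exponentials shows that these sites
contribute at least $-C_ap_x$. Altogether,
\begin{equation}\label{key}
\Phi(p,w)\ge\int_xp_x\big[\ell(r_x,g(r_x))+\gamma h'(r_x)-Ca^2\big]-C_a\,(p_a+p_L).
\end{equation}

Use the front for $|t|\le t_*$, and join it linearly to the uniform values
$r_\mp$. The joins cost nothing as $t_*\to\infty$, because
$\Phi\ge-(2a^{-2}+m^2)\int_xp_x$. Each site then sweeps the gap once, and
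$\int\gamma h'\,\rmd r=0$. By (\ref{key}), the gap contributes to
$L^{-1}\int\Phi\,\rmd t$ at least
\[
\int_{r_-}^{r_+}\ell(r,g(r))\,\rmd r-Ca^2-C_a/L .
\]

Treat in this way finitely many gaps, chosen so that the others have total
length below $\epsilon$. On the rest of $[0,r_0+\epsilon]$ use the uniform flow.
The endpoint $r_0+\epsilon$ exceeds the lattice value of $r_m$ for large $L$ and
small $a$, so this is a trajectory. Under Lim the uniform parts contribute
$\int\min_{g'>0}\ell(r,g')\,\rmd r$. This bounded integrand equals
$\ell(r,g(r))$ outside a set of measure at most $2\epsilon$. Finally
$y(r_0)g_0=\int_{r_0}^\infty\ell(r,g_0)\,\rmd r$. So the upper limit of $e[r]$
is at most $-Q[g]/2+O(\epsilon)$, which proves (\ref{main}).

The uniform trajectory has ${\rm Lim}\,e_{\rm u}=-Q[g_{\rm u}]/2$, where
$g_{\rm u}=\min\{(2s)^{-1/3},g_0\}$ is the unique pointwise minimizer of $\ell$
on $(0,g_0]$. It is exact precisely when $g_{\rm u}$ is concave, which is the
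stated criterion.\eop

The mechanism has a simple form. For a front with squared slope $U(r)$, a formal
continuum limit of (\ref{F}) gives
\[
\int\rmd r\,\Big[\ell(r,g)+\frac{U(r)}4\,\frac{g''(r)}{g(r)}\Big].
\]
Thus $U\ge0$ is a Lagrange multiplier for $g''\le0$, the monotonicity of the
Parisi function. The uniform flow sets $U=0$ and misses this constraint.
Optimizing over fronts restores it. By (\ref{dual}), the mass profile across the
optimal front is the MP self-energy $\lambda_\gamma$.

We now apply the criterion to the standard models in $d=1$, below the Larkin
mass. For $-B'=(1+z)^{-\alpha}$ one has
$B''^{-1/3}\propto(1+z)^{(1+\alpha)/3}$. Fronts are needed exactly when
$\alpha>2$, which is the region of non-marginal one-step RSB \cite{mp,lmw}. For
$B=\rme^{-z}$ they are always needed. In these cases Theorems
\ref{t1}--\ref{t3} show that, on large fine lattices, every
translation-invariant gradient method stops a finite distance above the
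ground-state energy, while the front comes arbitrarily close to it.

For $B=\rme^{-z}$ the massless limit is explicit. The minimum of $Q$ converges
as $m\to0$ to that of the massless functional: use $\min\{g,g_0\}$ as a trial
function in one direction, and Helly and Fatou in the other. With
$s=4\rme^{-2r}$, take
\[
g=2^{-1/3}\Big(r+\frac12\Big),\qquad h=\frac1{1+2r}-\rme^{-2r}\ge0 .
\]
These satisfy (\ref{h}). For any positive concave $\tilde g$, convexity of
$\ell$ gives
$Q[\tilde g]-Q[g]\ge-\int h''(\tilde g-g)\,\rmd r=-\int h\,\rmd\tilde g'\ge0$, so
$g$ is the minimizer. The front obeys
$\psi'=2^{1/3}[1-(1+2\psi)\rme^{-2\psi}]^{1/2}$. Evaluating $Q$ at $g_{\rm u}$
and at $g$ gives, as $m\to0$,
\[
{\rm Lim}\,e_{\rm u}\to-\frac98=-1.125,\qquad
{\rm Lim}\,e_N\to-\frac3{2^{4/3}}\approx-1.191 .
\]

To conclude, the large-$N$ FRG becomes a variational principle once its mass may
depend on position. Every trajectory is an algorithm, the uniform one marks the
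limit of translation-invariant gradient methods, and the best one yields the
exact ground-state energy in $d=1,2,3$, including the one-step phase. In that
phase the flow ends at the edge $r_0$ of the Parisi solution. The correlator of
Theorem \ref{t1} then has the form (\ref{sc}) with a single constant fixed by
that solution, as found for equilibrium in \cite{lmw}, although no anomaly was
inserted. Our statement about the correlator concerns the outputs of the
algorithm rather than exact minimizers. All results are at $T=0$ with
$N\to\infty$ taken first, and exactness is claimed only in the continuum limit.
Whether the lattice pins the front at fixed $a$, and how fronts modify the $1/N$
expansion of the KPZ problem, remain open.

\end{document}
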